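\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}
\usepackage[margin=0.75in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\cO{{\mathcal O}}
\newcommand\cT{{\mathcal T}}
\newcommand\cL{{\mathcal L}}
\newcommand\cS{{\mathcal S}}
\newcommand\bA{{\mathbb A}}
\newcommand\bC{{\mathbb C}}
\newcommand\bN{{\mathbb N}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\sF{{\mathscr F}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fm{{\mathfrak m}}
\newcommand\fq{{\mathfrak q}}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\LCT}{LCT}
\DeclareMathOperator{\ILCT}{ILCT}
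\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Accumulation points of foliated log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The log canonical thresholds and the interpolated thresholds of foliations, in any dimension and rank, are special cases of thresholds of differential forms. We show that the latter are computed by divisors, that they satisfy the ascending chain condition, and that their accumulation points in dimension $n$ are exactly the thresholds in dimension $n-1$. In particular, for $n\geq2$ the closure of the set of interpolated thresholds is a set of rational numbers of order type $\omega^n+1$. Along the way we prove that every foliation has a birational model with log canonical singularities. Integrability is never used.
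\end{abstract}

\maketitle

\section*{Introduction}
Many inductive arguments in birational geometry depend on knowing which numbers occur as log canonical (lc) thresholds. For varieties there are two basic results, conjectured by Shokurov and by Koll\'ar respectively. We write ACC and DCC for the ascending and descending chain conditions.

\begin{thm}[{\cite[Theorems 1.1 and 1.11]{HMX}}]\label{hmx}
The lc thresholds of $n$-dimensional pairs with coefficients in a fixed DCC set satisfy the ACC. For thresholds of $\bQ$-Cartier Weil divisors on lc varieties, the accumulation points in dimension $n$ are thresholds in dimension $n-1$.
\end{thm}

For foliations two kinds of thresholds have been studied. Both make sense for a \emph{distribution}, that is, a saturated subsheaf $\sF\subset T_X$ which need not be closed under the Lie bracket.

\begin{defn}\label{defn_fol}
Let $X$ run over the normal varieties of dimension $n$ and $\sF$ over the distributions on $X$.
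\begin{enumerate}
\item $\LCT_{n,r}(I,J)$ is the set of numbers $\sup\{s\mid(\sF,\Delta+sM)\text{ is lc}\}$, where $\sF$ has rank $r$, the pair $(\sF,\Delta)$ is lc, $M\neq0$ is effective and $\bR$-Cartier, and the coefficients of $\Delta$ and $M$ lie in $I$ and $J$ respectively.
\item $\ILCT_n$ is the set of \emph{interpolated thresholds} $\sup\{t\in[0,1]\mid tK_\sF+(1-t)K_X\text{ is lc}\}$, where $K_X$ and $K_\sF$ are $\bQ$-Cartier and at least one such $t$ exists.
\end{enumerate}
\end{defn}

Chen \cite{Chen} proved the ACC for the thresholds in (1) for foliations with $n\leq3$. For algebraically integrable foliations it holds in all dimensions by \cite{DLM}; see also \cite{CHLX}. M\textsuperscript{c}Kernan conjectured the ACC for interpolated thresholds of foliations and proved it for surfaces, and Cascini, Liu, Spicer and Svaldi \cite{CLSS} proved the algebraically integrable case.

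Our aim is the analogue of the whole of Theorem~\ref{hmx}, including the accumulation points. For this we pass to a class of objects which is stable under restriction. If $\fa$ is a finite set of differential forms and $w$ is a divisorial valuation, let $w(\fa)$ be the least order of vanishing along $w$ of a member of $\fa$, viewed as a logarithmic form (see Section~\ref{orders}). We write $A_X$ for the log discrepancy.

\begin{defn}\label{defn_main}
A \emph{weighted system} on a klt variety $X$ is a function $\Phi(w)=\sum_lc_l\,w(\fa_l)$, where $c_l>0$ and each $\fa_l$ is a finite set of nonzero reflexive differential forms of arbitrary degrees. Some of the $\fa_l$ are declared \emph{differential}, and the others consist of functions. We require that the total weight $t(\Phi)$ of the differential sets be at most $1$. The system is \emph{lc} if $\Phi\leq A_X$.

Let $x$ run over the scheme-theoretic points of codimension at most $n$ on klt varieties, and $w$ over the divisorial valuations centred on $\operatorname{Spec}\cO_{X,x}$.
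\begin{enumerate}
\item $\cT_n$ consists of $0$ and of those numbers $\inf_wA_X(w)/w(\fa)$ which are less than $1$.
\item $\cL_n(I)$ consists of $0$ and of the finite numbers $\inf_w(A_X(w)-\Phi(w))/w(\fb)$, where $\Phi$ is lc at $x$ with weights in $I$, and $\fb$ consists of functions.
\end{enumerate}
The infima are taken where the denominator is positive. Thus $\cT_0=\cL_0(I)=\{0\}$.
\end{defn}

\begin{thm}\label{main}
Let $n\geq1$.
\begin{enumerate}
\item Each infimum in Definition~\ref{defn_main} is attained by a divisor.
\item $\cT_n$ satisfies the ACC, and so does $\cL_n(I)$ if $I$ satisfies the DCC.
\item The set of accumulation points of $\cT_n$ is $\cT_{n-1}$. If $I$ is finite, the set of accumulation points of $\cL_n(I)$ is $\cL_{n-1}(I)$.
\end{enumerate}
\end{thm}

For distributions this has the following consequences.

\begin{thm}\label{main_fol}
Let $n$ and $r\leq n$ be arbitrary.
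\begin{enumerate}
\item Every threshold in $\LCT_{n,r}(I,J)$ is computed by a divisor. This set satisfies the ACC if $I$ and $J$ satisfy the DCC.
\item If $I$ is finite, the accumulation points of $\LCT_{n,r}(I,\bN)$ lie in $\cL_{n-1}(I\cup\{1\})$. They are rational if $I\subset\bQ$.
\item $\ILCT_n$ satisfies the ACC and its accumulation points lie in $\cT_{n-1}$. For $n\geq2$ its closure consists of rational numbers and, listed in decreasing order, has order type exactly $\omega^n+1$. The same holds if only foliations are allowed.
\end{enumerate}
\end{thm}

We do not decide which members of $\cT_{n-1}$ are limits of thresholds of foliations. The proof of Theorem~\ref{main}(1) passes through a weak form of resolution of singularities.

\begin{thm}\label{main_model}
For every distribution $\sF$ on a normal quasi-projective variety $X$ there is a projective birational morphism $Y\to X$, with $Y$ $\bQ$-factorial and klt, such that $(\sF_Y,E^{\mathrm{ninv}})$ is lc. Here $E^{\mathrm{ninv}}$ is the sum of the non-invariant exceptional divisors.
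\end{thm}

For foliations in dimension at most three, stronger resolution theorems are known \cite{Sei,Cano,MP13}. See \cite{BS} for partial results in higher dimension.

The proof of Theorem~\ref{main} has three parts. First, a maximum principle for tensor fields shows that thresholds can be tested on divisors which the ordinary minimal model program (MMP) extracts. It refines the theorem of Campana and P\u{a}un \cite{CP} in a local setting, and it combines a Monge--Amp\`ere equation with the Bochner formula as in \cite{Gue}. Second, we find a divisor computing the threshold, using compactness of valuation spaces as in \cite{JM} and bounded families of complements as in \cite{Xu}. Third, we run an MMP on that divisor, following the pattern of \cite{MP04,HMX,BZ}. Where those papers use effective birationality, we use the bound of Birkar and Chen on multiplicities of fibres.

Section 1 contains the notation and the quoted results. Sections 2 and 3 carry out the first two parts, and Section 4 prepares the third. Section 5 proves a gap theorem, which gives the ACC, and constructs lc models. The theorems above are proved in Section 6.

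\section{Preliminaries}
Varieties are quasi-projective and, unless stated otherwise, defined over $\bC$. A \emph{divisorial valuation} is $q\cdot\ord_E$ with $E$ a prime divisor over $X$ and $q\geq0$ real. We write $E(\,\cdot\,)$ for the values of $\ord_E$.

\subsection{Orders of tensors}\label{orders}
Let $\theta$ be a nonzero rational section of a tensor construction on $\Omega^1$, and let $z$ be a uniformiser at $E$. We define $E(\theta)$ as the largest integer $e$ such that, at the generic point of $E$, $z^{-e}\theta$ is a section of the same construction on $\Omega^1(\log E)$. We extend this homogeneously to divisorial valuations, and to finite sets by taking minima. The following facts are checked in a logarithmic frame.
\begin{enumerate}
\item[(O1)] Orders add under tensor products and do not drop under contraction. We have $w(\dlog f)\geq0$. Also $w(\dlog f_1\wedge\dots\wedge\dlog f_p)=0$ if the initial forms of the $f_i$ are algebraically independent. If $w$ is monomial for an snc pair, then $w(\theta)$ is the least value of a coefficient of $\theta$ in a logarithmic frame.
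\item[(O2)] If $K\subset K'$ is an extension of function fields and $w$ is divisorial on $K'$, then $w|_K$ is divisorial, and a form of $K$ has the same order for $w$ and for $w|_K$.
\item[(O3)] If $K_X=\Div\eta$, then $A_{X,B}(w)=w(\eta)-w(K_X+B)$.
\item[(O4)] Suppose $E(\fa)=0$, and let $s$ be a uniformiser at $E$. Write each member of $\fa$ as $\omega'+\omega''\wedge\dlog s$ with $\omega',\omega''$ regular along $E$, and let $\fa|_E$ consist of the restrictions of all $\omega'$ and $\omega''$. Its orders do not depend on $s$. A prime divisor $u$ over $E$ is a component of some $E\cap E'$ on a log resolution. Let $w_j$ be the monomial valuation there with weights $(j,1)$. Then
\[w_j(\fa)=u(\fa|_E)\quad\text{for }j\gg0,\qquad A_{X,E+B}(w_j)=A_{E^\nu,\Diff(B)}(u).\]
\end{enumerate}

Let $(X,S)$ be an lc pair with $S$ reduced. A \emph{log form} on $(X,S)$ is a rational form which in codimension one is regular apart from logarithmic poles along $S$.

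\begin{thm}[{\cite[Theorem 1.5]{GKKP}}]\label{gkkp}
A log form on $(X,S)$ has nonnegative order at every divisor over $X$.
\end{thm}

Weighted systems on $(X,S)$ and their thresholds are defined as in Definition~\ref{defn_main}, using log forms and $A_{X,S}$. They pull back to dlt modifications and to crepant finite covers. Suppose that $X$ is klt and $S=\Div g$. Multiply the differential sets by $g$, and add the set $\{g\}$ with weight $1-t(\Phi)$, omitting it if the weight is zero. This gives a weighted system $\Phi^S$ on $X$ with
\begin{equation}\label{absorb}
\Phi^S(w)=\Phi(w)+w(S),\qquad A_X-\Phi^S=A_{X,S}-\Phi .
\end{equation}

\subsection{Distributions}
Let $\xi$ be a rational section of $\det\sF\subset\bigwedge^rT_X$, so that $K_\sF=-\Div\xi$, and let $K_X=\Div\eta$. Put $\epsilon(E)=0$ if $E$ is invariant and $\epsilon(E)=1$ otherwise. Then $E(\xi)$ is the usual order of $\xi$ along $E$ minus $\epsilon(E)$. So if $D=tK_\sF+(1-t)K_X+\Delta$ is $\bR$-Cartier, the discrepancy of $E$ plus $t\epsilon(E)+1-t$ is the value at $E$ of
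\begin{equation}\label{logdisc}
w\longmapsto(1-t)\,w(\eta)-t\,w(\xi)-w(D).
\end{equation}
This is the \emph{log discrepancy} of $D$, and $D$ is \emph{lc} if it is nonnegative. For $t=1$ we say that $(\sF,\Delta)$ is lc.

Suppose that $\eta$ generates $\cO(K_X+S)$ and $\xi$ generates $\cO(-K_\sF-S^{\mathrm{ninv}})$. Then $\omega_\sF=\iota_\xi\eta$ is a log form, and $w(\omega_\sF)=w(\xi)+w(\eta)$. Hence the log discrepancy of $t(K_\sF+S^{\mathrm{ninv}})+(1-t)(K_X+S)$ is
\begin{equation}\label{formdisc}
A_{X,S}(w)-t\,w(\omega_\sF).
\end{equation}

\subsection{Base fields}
From Corollary~\ref{kollar} on, we also use varieties over an algebraically closed field $k$ of finite transcendence degree over $\bC$. Dimensions and canonical divisors are then relative to $k$, and valuations are trivial on $k$. The forms in a weighted system remain differentials over $\bC$.

Such an object comes from the generic fibre of a morphism of complex varieties by an algebraic extension of the base field. This extension changes neither orders nor log discrepancies. Conversely, a point $x$ of codimension $n$ is a closed point of the generic fibre of a suitable map to affine space, and the geometric generic fibre has dimension $n$. We call this \emph{localising at $x$}.

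\subsection{Boundedness results}
A boundary is \emph{standard} if it has the form $\sum(1-1/m_P)P$ with $m_P\in\bN$.

\begin{thm}[{\cite[Theorems 1.7 and 1.8]{Bir19}}]\label{compl}
For each $n$ there is an $N$ with the following property. Let $(Y,B)$ be lc of dimension at most $n$, with coefficients standard or $1$. Suppose that $Y$ is of Fano type over $Z$ and that $-(K_Y+B)$ is nef over $Z$. Then over a neighbourhood of any point of $Z$ there is $\Gamma\geq B$ with $(Y,\Gamma)$ lc and $N(K_Y+\Gamma)\sim0$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Bir21}}]\label{bab}
Fix $\delta>0$. The projective varieties $Y$ of a given dimension which admit a $\delta$-lc pair $(Y,B)$ with $-(K_Y+B)$ ample form a bounded family.
\end{thm}

\begin{thm}[{\cite[Corollary 1.5]{BC}, extending \cite{Bir23}}]\label{mult}
Let $(Y,B)$ be a klt pair with rational coefficients, and let $Y\to C$ be a contraction onto a smooth curve with $-(K_Y+B)$ ample over $C$. Suppose that every divisor over $Y$ which does not dominate $C$ has log discrepancy at least $\delta>0$. Then the multiplicities of the fibres are bounded in terms of $\dim Y$ and $\delta$.
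\end{thm}

The statement in \cite{BC} is for $K_Y+B\sim_\bQ0$ over $C$. One reduces to it by adding a general relatively ample divisor with small coefficients.

\section{A maximum principle for tensor fields}
In this section $X$ is normal and affine of dimension $n$. A \emph{tensor of rank $r\geq0$} is a nonzero section of $T^{\otimes r}$ over the smooth locus of $X$.

\subsection{The inequality}
\begin{defn}
Let $\fq\neq0$ be an ideal and $c\geq0$. A prime divisor $E$ over $X$ is \emph{$(\fq,c)$-extremal} if there is a rational $m$-canonical form $\eta$ such that $P(\eta)/m-cP(\fq)$ is
\begin{itemize}
\item nonnegative for every prime divisor $P$ over $X$,
\item at least $1$ for every prime divisor $P$ on $X$, and
\item zero for $P=E$.
\end{itemize}
The valuations $q\cdot\ord_E$ with $q\geq0$ are then also called extremal.
\end{defn}

\begin{thm}\label{maxprin}
Let $v$ and $w$ be $(\fq,c)$-extremal, with $w(f)\geq v(f)$ for all $f\in\cO(X)$. Then every tensor $\xi$ of rank $r$ satisfies
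\[w(\xi)+rc\,w(\fq)\geq v(\xi)+rc\,v(\fq).\]
\end{thm}
\begin{proof}
Suppose that the right side exceeds the left side by $g>0$. Then $w$ is nontrivial. We construct K\"ahler metrics whose volume concentrates near $v$ and $w$, and compare the length of $\xi$ in the two regions.

There are three parameters, chosen in this order: a small rational $\ep>0$, a large $T$, and $0<\sigma\leq e^{-T^2}$. Constants $C,C_0,C_1,C_2$ depend on none of them, and $C_\ep$ depends only on $\ep$. For the theorems of Aubin--Yau, Ko{\l}odziej and Skoda and the Chern--Levine--Nirenberg inequality we refer to \cite{GZ}.

\smallskip\noindent\emph{Step 1: Notation.}
Embed $X$ in affine space and let $\overline X$ be the normalisation of its projective closure. Put $\rho=\log(1+|x|^2)$ and $\psi=c\log\sum|q_j|^2$, where the $q_j$ generate $\fq$. Let $\eta_v,\eta_w$ be $m$-canonical forms as in the definition.

Take a resolution $W\to\overline X$ on which the $q_j$ define a morphism to projective space. Choose it so that an snc divisor $\sum D_i$ contains the exceptional locus, the divisor at infinity, the divisors defining $v$ and $w$, and the divisors of $\fq$, $\eta_v$ and $\eta_w$. The forms $dd^c\rho$ and $dd^c\psi$ extend from the complement of $\sum D_i$ to smooth semipositive forms $\theta_\rho$ and $\theta_\psi$. Fix a K\"ahler form $\omega_W$ in the class of an ample divisor $H$. Fix equations $s_i$ of the $D_i$ and metrics on $\cO(D_i)$ with curvature $\theta_i$.

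For $\bullet\in\{v,w\}$ and a large integer $j$ we have
\[|\eta_\bullet|^{2/m}e^{-\psi-j\rho}=\prod|s_i|^{2a_i-2}\,dV_\bullet,\qquad\Ric dV_\bullet=\theta_\psi+j\theta_\rho-\sum(a_i-1)\theta_i .\]
Here $dV_\bullet$ is a smooth volume form. The numbers $a_i=a_{\bullet,i}$ are nonnegative, at least $1$ if $D_i$ is not exceptional, and zero for the divisor defining $\bullet$.

Choose a positive integer $p$ such that $|\xi|^2_{\omega_W}e^{r\psi-p\rho}\prod_{\mathrm{exc}}|s_i|^{2p}$ is continuous on $W$ and vanishes at infinity and on the exceptional divisors. The form $\omega_0=(rj+p)\theta_\rho$ represents a nef and big divisor $L$, pulled back from $\overline X$ and supported at infinity. Put $\omega_\ep=\omega_0+\ep\omega_W$ and $V=\int\omega_\ep^n$, so that $C^{-1}\leq V\leq C$.

\smallskip\noindent\emph{Step 2: Two measures.}
Put $\ell_i=\log(|s_i|^2+\sigma)$, $\Theta_i=\theta_i+dd^c\ell_i$ and $\chi_i=\sigma/(|s_i|^2+\sigma)$. Then $\Theta_i\geq-C\chi_i\omega_W$. Say $\bullet=q\cdot\ord_{D_0}$, and put $\tau=e^{-qT}$. Let $f_\bullet$ be the smooth probability measure proportional to
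\[\Big(\frac{\tau}{(|s_0|^2+\tau)^2}\Big)^{\ep}\prod_ie^{(a_i+\ep-1)\ell_i}\,dV_\bullet .\]
Its density has $L^{p'}$-norm at most $C_\ep e^{CT}$, for some $p'=p'(\ep)>1$.

Suppose $q>0$. Near a point of $D_0$ lying on no other $D_i$, take coordinates $(z_1,z')$ with $D_0=\{z_1=0\}$. Put $R_T(\zeta,z')=(\sqrt\tau\,\zeta,z')$ for $\zeta\in\bC^*$. We call this a \emph{rescaled chart}. As $T\to\infty$, the measure $R_T^*f_\bullet$ converges locally uniformly to a positive volume form. Moreover, finitely many compact subsets of rescaled charts carry all but an arbitrarily small part of the mass, uniformly in $\sigma$ and large $T$. Both claims follow from the integrability of $x^{\ep-1}(1+x)^{-2\ep}$ on $(0,\infty)$ and of $|s_i|^{2(a_i+\ep-1)}$ on $W$. If $q=0$, the same holds for ordinary charts of $W\setminus\bigcup D_i$, with $R_T$ the identity.

By Skoda's theorem there is $\alpha_0>0$ such that $\int e^{-\alpha_0\phi}\omega_W^n\leq C$ for every $(\omega_0+\omega_W)$-psh function $\phi$ with $\sup\phi=0$. On a compact subset of a rescaled chart we have $f_\bullet\leq C_\ep e^{qT}\omega_W^n$. So there is a $C_0$ such that, uniformly in $\phi$,
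\begin{equation}\label{skoda}
f_\bullet\{\phi<-C_0T\}\longrightarrow0\qquad(T\to\infty).
\end{equation}

\smallskip\noindent\emph{Step 3: The equation.}
Put $K=(8n+4)/g$, $\gamma=K/T$ and $\Lambda=C_0K+\log2$. For $\lambda\in[-5\Lambda,-\Lambda]$, the Aubin--Yau theorem gives a K\"ahler form $\omega=\omega_\ep+dd^c\varphi$, smooth in $\lambda$, with
\[\omega^n=e^{\gamma\varphi}(f_v+e^\lambda f_w).\]
Put $\phi=\varphi-\sup\varphi$. By \eqref{skoda}, $e^{-\Lambda}\leq\int e^{\gamma\phi}f_\bullet\leq1$ for large $T$. Hence $|\gamma\sup\varphi|\leq C$, and $\mu(\lambda)=\int e^{\gamma\varphi+\lambda}f_w$ satisfies
\[\Big|\log\frac{\mu}{V-\mu}-\lambda\Big|\leq\Lambda .\]

For fixed $T$, Ko{\l}odziej's estimate bounds $\phi$ independently of $\sigma$ and $\lambda$. The Chern--Levine--Nirenberg inequality then bounds $\int\big|\log|s_i|\big|\,\omega_W\wedge\omega^{n-1}$ independently of $\sigma$ and $\lambda$. So we can fix $\sigma=\sigma(T)$ such that $\int\chi_i\,\omega_W\wedge\omega^{n-1}\leq\ep$ for all $i$ and $\lambda$.

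By the mean value theorem there is $\lambda=\lambda(T)$ at which $\log(\mu/(V-\mu))$ has derivative at least $1/2$. We fix this $\lambda$. Then
\begin{equation}\label{mass}
\mu\geq\tfrac12Ve^{-6\Lambda},\qquad\mu'\geq\mu/4 .
\end{equation}

\smallskip\noindent\emph{Step 4: An almost subharmonic function.}
Put
\[u=\log|\xi|^2_\omega+r\psi-p\rho+p\sum_{\mathrm{exc}}(\log|s_i|^2-\ell_i)-\phi .\]
Then $e^u$ is continuous on $W$, and $u$ is smooth where it is finite.

Call a smooth form $\beta\geq0$ \emph{small} if $\int\beta\wedge\omega^{n-1}\leq C\ep$. The forms $-\Theta_i$, $-\ep\,dd^c\ell_i$ and $\ep\,dd^c\log(|s_0|^2+\tau)$ are bounded above by small forms. So is $\gamma\omega_\ep$ for large $T$. So is $\Theta_i$ for exceptional $D_i$, because $D_i\cdot L^{n-1}=0$. The function $\log(e^x+e^y)$ is convex, so $\Ric(f_v+e^\lambda f_w)$ is at most a pointwise convex combination of $\Ric f_v$ and $\Ric f_w$. Therefore
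\[\Ric\omega\leq\theta_\psi+j\theta_\rho+\beta_1\]
with $\beta_1$ small.

Write $\Delta=\tr_\omega dd^c$. The Bochner formula gives $\Delta\log|\xi|^2_\omega\geq-r\tr_\omega(\theta_\psi+j\theta_\rho+\beta_1)$. Also $-\Delta\phi\geq-n+\tr_\omega\omega_0$. By the choice of $\omega_0$, there is a small $\beta$ such that, where $u$ is finite,
\begin{equation}\label{subh}
\Delta u\geq-n-\tr_\omega\beta .
\end{equation}

\smallskip\noindent\emph{Step 5: Limits.}
In a rescaled chart the functions $R_T^*\phi/T$ are nonpositive, and their complex Hessians are locally bounded below by $-C/T$. By \eqref{skoda} they converge in $L^1_{\mathrm{loc}}$ to a psh function, along a sequence $T\to\infty$. If $q>0$, the limit is independent of $\zeta\in\bC^*$ because it is bounded above. The limits therefore glue to a psh function, bounded above, on a Zariski open subset of $D_0$, or of $W$ if $q=0$. Such a function is a constant $b_\bullet\in[-C_0,0]$.

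Integration by parts shows that the Euclidean trace of $R_T^*\omega$ has integral $O(T)$ on compact sets. So it is at most $T^2$ outside a set whose measure tends to $0$. By the equation and \eqref{skoda}, the determinant of $R_T^*\omega$ is bounded below outside another such set. Hence $R_T^*\omega$ is comparable to the Euclidean metric up to powers of $T$ outside these sets. Also $e^{\bullet(\xi)T/2}R_T^*\xi$ converges to a nonzero holomorphic tensor. It follows that $u/T$ converges in $f_\bullet$-probability to
\[U_\bullet=-\bullet(\xi)-rc\,{\bullet}(\fq)-b_\bullet .\]

Let $\tilde u$ be a regularised maximum of $u$ and $-CT$, where $C>|U_v|+|U_w|$. It is smooth and satisfies \eqref{subh} on all of $W$. Since $\int\tr_{\omega_W}\omega\;\omega_W^n\leq C$, Skoda's theorem and H\"older's inequality give $\int e^{\alpha_1u}\omega_W^n\leq C$ for some $\alpha_1>0$. Together with the $L^{p'}$-bound of Step 2, this makes $\tilde u/T$ uniformly integrable for the measures $f_\bullet$. Thus
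\begin{equation}\label{L1}
\int|\tilde u/T-U_\bullet|\,f_\bullet\longrightarrow0 .
\end{equation}

\smallskip\noindent\emph{Step 6: We show that $b_w\leq b_v+C_1\ep$.}
Choose points $x_T$ in a compact subset of a rescaled chart of $w$ with $\phi(x_T)/T\to b_w$. Fix $e\in\bN$ with $e\ep\in\bZ$. By the Ohsawa--Takegoshi theorem \cite{Dem} there are an ample divisor $A$, independent of $e$ and $\ep$, and sections $G_T$ of $e(L+\ep H)+A$, such that $|G_T(x_T)|^2=\exp(e\phi(x_T))$ and $\int|G_T|^2\exp(-e\phi)\,\omega_W^n$ is bounded in $T$.

Write $G_T=\sum y_aG_a$ in a fixed basis whose initial forms with respect to $v$ are linearly independent. Integrate over a compact subset of a rescaled chart of $v=q\cdot\ord_{D_0}$. There $\phi\leq(b_v+o(1))T$ by Hartogs' lemma, so
\[\log|y_a|^2\leq\big(eb_v+q+v(G_a)+o(1)\big)T .\]
Evaluating at $x_T$ gives $eb_w\leq eb_v+q+\max_a(v(G_a)-w(G_a))$.

Fix sections of $e_1L-H$ and $e_1L-A$ for some large $e_1$. Multiplying $G_a$ by the $e\ep$-th power of the first and by the second gives a section of a multiple of $L$, hence an element of $\cO(X)$. As $w\geq v$ on $\cO(X)$, we get $v(G_a)-w(G_a)\leq C_1(e\ep+1)$. Now let $e\to\infty$.

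\smallskip\noindent\emph{Step 7: Conclusion.}
Put $\pi=e^\lambda f_w/(f_v+e^\lambda f_w)$ and $h=-\gamma\,\partial\varphi/\partial\lambda$. Differentiating the equation gives $\Delta h=\gamma(h-\pi)$. Hence $0\leq h\leq1$ by the maximum principle, $\int h\,\omega^n=\mu$, and
\[\mu'=\int(1-h)\pi\,\omega^n=\int h(1-\pi)\,\omega^n .\]
Consider the probability measures $\nu_w=(1-h)\pi\omega^n/\mu'$ and $\nu_v=h(1-\pi)\omega^n/\mu'$. They satisfy $\nu_\bullet\leq Cf_\bullet$ by \eqref{mass}. By \eqref{subh},
\[\gamma\mu'\Big(\int\tilde u\,\nu_w-\int\tilde u\,\nu_v\Big)=-\int\tilde u\,\Delta h\,\omega^n=-\int h\,\Delta\tilde u\,\omega^n\leq n\mu+C\ep .\]
Divide by $\mu'$ and let $T\to\infty$. By \eqref{mass} and \eqref{L1} we obtain $K(U_w-U_v)\leq4n+C_2\ep$. But $U_w-U_v\geq g-C_1\ep$ by Step 6, and $Kg=8n+4$. This is a contradiction for small $\ep$.
\end{proof}

\subsection{Two consequences}
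\begin{prop}\label{dlt}
There is a projective birational morphism $X'\to X$, with reduced exceptional divisor $S$, such that $(X',S)$ is $\bQ$-factorial dlt and the following holds. If $\Delta\geq0$, $t\in[0,1]$ and $D=tK_\sF+(1-t)K_X+\Delta$ is $\bR$-Cartier, then the log discrepancy of $D$ is nonpositive at every component of $S$.
\end{prop}
\begin{proof}
Take a log resolution with its reduced exceptional divisor, and run the MMP over $X$ with scaling of an ample divisor. After finitely many steps we reach a $\bQ$-factorial dlt pair $(X',S)$ such that $K_{X'}+S$ is a limit of movable classes \cite[Theorem 2.3]{Fuj}.

Let $E$ be a component of $S$. Choose $\fq$ with $\fq\cO_{X'}=\cO(-Z)$ and $-Z$ ample. For rational $c>0$, some multiple of $K_{X'}+S-cZ$ has a section which does not vanish along $E$. This section shows that $E$ is $(\fq,c)$-extremal. Apply Theorem~\ref{maxprin} with $v$ trivial and let $c\to0$. We find that every tensor has nonnegative order at $E$.

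The pairs $(t,\Delta)$ with given support for which $D$ is $\bR$-Cartier form a rational polyhedron, on which \eqref{logdisc} is affine. So we may assume that $mt\in\bZ$ and that $mD$ is Cartier. Choose a rational function $g$ with $\Div g\geq mD$, with equality near the generic point of the centre of $E$. Then $g\,(\eta^{-1})^{\otimes m(1-t)}\otimes\xi^{\otimes mt}$ is a tensor, because $\Delta\geq0$. Its order at $E$ is $-m$ times the log discrepancy.
\end{proof}

\begin{prop}\label{approx}
Let $X$ be klt with $K_X\sim_\bQ0$. Let $v=\ord_E$ with $E$ exceptional, and put $\fq_m=\{f\mid v(f)\geq m\}$. Let $w_m$ be a divisorial valuation which computes the lc threshold of $\fq_m$ on some affine open subset of $X$, scaled so that $w_m(\fq_m)=m$. Then
\[\liminf w_m(\xi)\geq v(\xi)\]
for every tensor $\xi$, as $m\to\infty$ through the multiples of a fixed integer.
\end{prop}
\begin{proof}
Choose $g_1,\dots,g_n\in\cO(X)$ with $v(g_i)=m_0>0$ and with algebraically independent initial forms. Fix $j\geq0$ with $C:=(n+j)m_0\geq A_X(v)$, and let $m$ be a multiple of $m_0$. Since $g_i^{m/m_0}\in\fq_m$, the form $g_1^j\,dg_1\wedge\dots\wedge dg_n$ shows that $v$ is $(\fq_m,C/m)$-extremal.

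The threshold computed by $w_m$ is $A_X(w_m)/m\leq A_X(v)/m$. Take $g\in\fq_m$ with $w_m(g)=m$. A pluricanonical generator, multiplied by the appropriate power of $g$, shows that $w_m$ is $(\fq_m,C/m)$-extremal on its open set.

Let $e\geq A_X(v)$ be an integer and let $\Jac$ be the Jacobian ideal of $X$. We argue as in \cite{ELS}. The asymptotic multiplier ideals satisfy $\fq_i\subset\mathcal J(\fq_\bullet^{\,i})\subset\fq_{i-e}$. So Takagi's subadditivity formula $\Jac\cdot\mathcal J(\fa^s\fb^t)\subset\mathcal J(\fa^s)\mathcal J(\fb^t)$ from \cite{Tak} gives $\Jac^{\ell}\cdot\,\fq_{\ell(m+e)}\subset\fq_m^\ell$ for all $\ell$. Hence $w_m\geq\theta_mv$ on regular functions, where $\theta_m=(m-w_m(\Jac))/(m+e)$.

Since $w_m(\Jac)\leq A_X(v)/\lct(\Jac)$, we have $\theta_m\to1$. Theorem~\ref{maxprin}, applied to $\theta_mv$ and $w_m$, gives $w_m(\xi)+rC\geq\theta_m(v(\xi)+rC)$.
\end{proof}

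\section{Divisors computing thresholds}
Let $X$ be affine and klt, and let $\eta$ generate $\cO(mK_X)$. A function on divisorial valuations is \emph{tensorial} if it has the form $-\sum e_j\,w(\Xi_j)$, where $e_j\geq0$ and the $\Xi_j$ are finite sets of tensors. For example, $A_X(w)=-w(\eta^{-1})/m$ is tensorial. If $\omega$ is a reflexive form, then $\omega^{\otimes m}\otimes\eta^{-1}$ contracts to a tensor of order $m(w(\omega)-A_X(w))$. It follows that, for every weighted system,
\begin{equation}\label{tensorial}
t(\Phi)A_X-\Phi\quad\text{and}\quad A_X-\Phi\quad\text{are tensorial.}
\end{equation}
After increasing $m$, the same argument applies to forms twisted by $\bQ$-principal Weil divisors.

\begin{thm}\label{exact}
Let $U$ be the spectrum of a localisation of $\cO(X)$. Let $\alpha,\alpha'$ be tensorial, with $\alpha\geq0$ on the valuations centred on $U$. Suppose that there are divisorial valuations $w_i$ centred on $U$ with
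\[A_X(w_i)=1,\qquad\alpha(w_i)\to0,\qquad\limsup\alpha'(w_i)<0 .\]
Then there is a prime divisor $E$ over $U$ with $\alpha(E)=0>\alpha'(E)$. It is an lc place of a pair $(X,\Gamma)$ which is lc near the generic point of its centre, and this centre contains the centres of infinitely many $w_i$.
\end{thm}
\begin{proof}
Take limits along a nonprincipal ultrafilter. Since $w_i(f)\leq1/\lct(f)$, the formula $v(f)=\lim w_i(f)$ defines a real valuation, with centre some $x\in U$. Let $\Xi$ be a finite set consisting of $\eta^{-1}$, the tensors occurring in $\alpha$ and $\alpha'$, and generators of the prime ideal $\fm$ of $x$.

\smallskip\noindent\emph{Step 1.} We claim that there are divisorial valuations $v_j$ with centre $x$ such that
\begin{equation}\label{better}
\liminf_jv_j(\xi)\geq\lim_iw_i(\xi)\qquad\text{for all }\xi\in\Xi .
\end{equation}
We use the following facts from \cite{JM,BFFU}. The function $A_X$ is lower semicontinuous, so $A_X(v)\leq1$. It is the supremum of the numbers $A_X(r_Wv)$, where $r_Wv\leq v$ is the monomial retraction of $v$ to an snc model $W$. On a sufficiently high model, $r_Wv$ agrees with $v$ on any given finite set of functions.

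Given $\ep>0$, choose $W$ with $A_X(r_Wv)\geq A_X(v)-\ep$. Choose a logarithmic frame $\dlog z_1,\dots,\dlog z_n$ at the centre of $v$ on $W$, with wedge product $\zeta$. Then $\eta=g\zeta^{\otimes m}$ with $v(g)=mA_X(r_Wv)$. Let $\xi_J$ denote the coefficients of $\xi\in\Xi$ in the dual frame.

Retract $v$ to a higher model and perturb the weights to rational numbers. We get a divisorial valuation $v'$ with centre $x$ and $A_X(v')\leq A_X(v)+\ep$, whose values on $g$ and the $\xi_J$ are within $\ep$ of those of $v$. Then $v'(\zeta)\leq3\ep$ and $v'(\dlog z_a)\geq0$. By Cramer's rule the vectors of the dual frame have order at least $-3\ep$. So, for $\xi$ of rank $r$,
\[v'(\xi)+(3r+1)\ep\geq\min_Jv(\xi_J)=\lim_i\min_Jw_i(\xi_J)\geq\lim_iw_i(\xi).\]
This proves the claim. In particular $\alpha'(v_j)<0$ for large $j$, so $v$ is nontrivial and $v(\fm)>0$.

\smallskip\noindent\emph{Step 2.} If $x$ has codimension one, its closure is the required divisor. Otherwise apply Proposition~\ref{approx} to each $v_j$, with thresholds taken at $x$. This allows us to assume, keeping \eqref{better}, that $v_j$ computes the threshold of an ideal at $x$.

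By \cite[Corollary 1.4.3]{BCHM} its divisor $E_j$ can be extracted near $x$ by a morphism $Y_j\to X$ with $-E_j$ ample. The pair $(Y_j,E_j)$ is lc and $-(K_{Y_j}+E_j)$ is ample over $X$. By Theorem~\ref{compl}, $v_j$ is an lc place of a pair $(X,\frac1{N'}\Div g_j)$ which is lc at $x$, where $N'$ does not depend on $j$.

By \eqref{better}, $v_j(g_j)=N'A_X(v_j)$ is bounded and $v_j(\fm)$ is bounded away from $0$. So there is an $h$ with $v_j(\fm^h)>v_j(g_j)$ for all $j$. Choose $y\colon X\to\bA^d$ such that $x$ is a closed point of the generic fibre. Fix $e_1,\dots,e_M\in\cO(X)$ which span $\cO_{X,x}/\fm^h$ over $\bC(y)$ and include generators of $\fm^h$.

Replace $g_j$ by a congruent $\bC(y)$-combination of the $e_a$, plus a general $\bC$-combination of the generators of $\fm^h$. This preserves $v_j(g_j)$. It also preserves log canonicity, because $(g_j)+\fm^h$ has threshold at least $1/N'$. So we may assume $g_j=\sum_ap_{j,a}(y)e_a$.

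\smallskip\noindent\emph{Step 3.} Let $V_j\subset\bA^d\times\bA^M$ be the graph of $(p_{j,a})_a$. After passing to a subsequence, the $V_j$ lie in an irreducible variety $Z$, no proper closed subset of which contains infinitely many of them. Take a log resolution $(\mathcal W,\mathcal D)$ of $X\times_{\bA^d}Z$ and of the divisor of $\sum p_ae_a$. After shrinking $Z$, it is log smooth over $Z$, and over the generic point of each $V_j$ it restricts to a log resolution $(W_j,D_j)$ of $(X,\Div g_j)$.

Through $T\cong\Omega^{n-1}\otimes K^{-1}$, each $\xi^{\otimes m}\otimes\eta^{\otimes R}$ with $R$ large is a rational covariant tensor. So $\alpha$ and $\alpha'$ are linear combinations of $A_X$ and of the orders of finitely many sets of covariant tensors. These tensors pull back to $\mathcal W$.

The bundle $\Omega^1_{W_j}(\log D_j)$ is the quotient of $\Omega^1_{\mathcal W}(\log\mathcal D)|_{W_j}$ by the conormal space of $V_j$. Lift the $V_j$ by their tangent planes to the Grassmann bundle of $Z$. After passing to a subsequence, choose $Z'$ for the lifts in the same way as $Z$. On $\mathcal W\times_ZZ'$ there is then one quotient bundle which restricts to every $\Omega^1_{W_j}(\log D_j)$. The coefficients of our sets of tensors in this bundle generate fractional ideals. By (O1), their restrictions to $W_j$ compute the orders at all lc places of $(X,\frac1{N'}\Div g_j)$, since these places are monomial.

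Principalise these ideals by a further log resolution, and shrink $Z'$ again. On its restriction to the $j$-th fibre, $v_j$ is a monomial combination of prime divisors which are lc places. The functions $\alpha$ and $\alpha'$ are linear on this cone, and their values at these prime divisors lie in a finite set independent of $j$. The centres of these divisors contain $x$, so $\alpha\geq0$ on them.

Suppose that none of them has $\alpha=0>\alpha'$. Then $\alpha'(v_j)\geq-C\alpha(v_j)$ for a constant $C$. This contradicts \eqref{better}, which gives $\alpha(v_j)\to0$ and $\limsup\alpha'(v_j)<0$. Finally, $v(\fm)>0$ shows that infinitely many $w_i$ have their centre in the closure of $x$.
\end{proof}

A \emph{Koll\'ar component} over a closed point is the exceptional divisor $E$ of a birational morphism $X'\to X$ which is an isomorphism elsewhere, with $(X',E)$ plt and $-E$ ample over $X$.

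\begin{cor}\label{kollar}
Let $\Phi,\Phi'$ be weighted systems on a klt variety $X$ over $k$, with $\Phi$ lc. Suppose that there are $w_i$ with $A_X(w_i)=1$, $\Phi(w_i)\to1$ and $\liminf\Phi'(w_i)>1$. Then there is a prime divisor $E$ over $X$ with $\Phi(E)=A_X(E)<\Phi'(E)$. After localising at a point of $X$, either $\dim X=1$ or we can take for $E$ a Koll\'ar component.
\end{cor}
\begin{proof}
Take $E$ from Theorem~\ref{exact} and localise at its centre. Suppose $\dim X\geq2$, and extract $E$ by $Y\to X$ with $-E$ ample and $(Y,E)$ lc. Theorem~\ref{gkkp}, applied on local index one covers of $E$, gives $w(\fa)\geq w(E)\,E(\fa)$ for every set $\fa$ of reflexive forms on $X$. An lc place $w$ of $(Y,E)$ has $A_X(w)=w(E)A_X(E)$, so it has the same properties as $E$. These places are the divisors computing the threshold of the primary ideal $\{f\mid E(f)\geq j\}$, for divisible $j$. One of them is a Koll\'ar component by tie-breaking \cite[\S2]{LX}.
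\end{proof}

\section{Weighted systems on Fano varieties}
\subsection{Fano models}
The following structure records what a weighted system leaves on a Koll\'ar component.

\begin{defn}
A \emph{Fano model} consists of a projective variety $Y$ over $k$ of positive dimension, a standard boundary $B=\sum(1-1/m_P)P$, a reduced divisor $F$ with no component in $B$, and $\bQ$-divisors $H$ and $L_l$. It also has finite sets $\fb_l$ of nonzero pairs $(\omega',\omega'')$ of rational forms. If $l$ is not a differential index, each pair is a function together with $0$. Let $u(\fb_l)$ be the least order of an entry, and put $\varphi_l(u)=u(\fb_l)+u(L_l)$. We require the following.
\begin{enumerate}
\item $(Y,B)$ is klt, $(Y,B+F)$ is lc, and $-(K_Y+B)$ is ample. Each of $F,H,L_l$ is $\bQ$-linearly equivalent to a multiple of $-(K_Y+B)$. We call this multiple its \emph{degree}.
\item At each prime divisor $P$, the coefficient of $H$ has denominator $m_P$, and that of $L_l$ has denominator dividing $m_P$.
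\item Adjoin an $m_P$-th root of a uniformiser at $P$, and let $h,g_l$ be local equations of $H,L_l$ on this cover. Then the forms
\begin{equation}\label{twist}
g_l(\omega'+\omega''\wedge\dlog h),\qquad g_l\,\omega''\qquad((\omega',\omega'')\in\fb_l)
\end{equation}
are regular there if $P\not\subset F$. If $P\subset F$, then $\varphi_l(P)=0$.
\end{enumerate}
The model is \emph{lc for the weights $c_l$} if $\sum c_l\varphi_l\leq A_{Y,B+F}$.
\end{defn}

Locally on $Y$, adjoin roots of equations so that $H$, $L_l$, $F$ and $K_Y+B$ become principal. By (2) this cover $U$ has ramification index $m_P$ over $P$. So it is klt, and $(U,S)$ is crepant to $(Y,B+F)$, where $S$ is the preimage of $F$. By (3) the forms \eqref{twist} are log forms on $(U,S)$, and their order is $\varphi_l$. We call these covers \emph{charts}. In particular $\varphi_l\geq0$.

\begin{lem}\label{tofano}
Let $\Phi=\sum c_l\,w(\fa_l)$ be lc on a klt variety $X$, and let $E$ be a Koll\'ar component with $\Phi(E)=A_X(E)$. Then $Y=E$ carries a Fano model with $F=0$ and $\deg L_l=E(\fa_l)/A_X(E)$, which is lc for the weights $c_l$. In particular $\sum c_l\deg L_l=1$.
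\end{lem}
\begin{proof}
Let $s$ be a uniformiser at $E$ and put $e_l=E(\fa_l)$. Put $B=\Diff_E(0)$, $H=(\Div s-E)|_E$ and $L_l=e_lH$. Let $\fb_l$ consist of the pairs obtained from $s^{-e_l}\fa_l$ in (O4). Condition (1) holds because $-(K_Y+B)\sim_\bQ A_X(E)H$.

At a prime divisor $P\subset E$, the plt pair $(X',E)$ is a quotient of a smooth pair by a cyclic group of order $m_P$ which acts faithfully on both normal coordinates. This gives (2). On the smooth cover write $s=z\tilde h$, where $z$ defines the preimage of $E$. The members of $z^{-e_l}\fa_l$ are log forms, and their restrictions with respect to $z$ are the forms \eqref{twist}. This gives (3).

Finally, (O4) gives $\varphi_l(u)=w_j(\fa_l)-e_lw_j(E)$ and $A_{Y,B}(u)=A_X(w_j)-A_X(E)w_j(E)$. Hence $(A_{Y,B}-\sum c_l\varphi_l)(u)=(A_X-\Phi)(w_j)\geq0$.
\end{proof}

\begin{lem}[Adjunction]\label{adj}
Consider a Fano model with $0<\deg F\leq1$. Then $\deg L_l\geq0$ for all $l$. Moreover, there is an lc pair $(V,S_V)$ of dimension $\dim Y$, with $S_V$ reduced and with sets $\fa_l$ of log forms, such that for all weights $c_l$:
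\begin{enumerate}
\item if the model is lc and $\sum c_l\deg L_l\leq1-\deg F$, then the system on $(V,S_V)$ is lc;
\item if $\sum c_l\deg L_l>1-\deg F$, then it is not lc.
\end{enumerate}
\end{lem}
\begin{proof}
Take the affine cone over $Y$ for a Cartier multiple of $-(K_Y+B)$. Let $w$ be centred on the cone, with restriction $u$ to $k(Y)$. There is a number $y\geq0$, proportional to the value of $w$ on the exceptional divisor $E$ over the vertex, such that the cone over a divisor $D$ as in (1) has value $u(D)+y\deg D$. The log discrepancy of $w$ for the cone over $(Y,B+F)$ is at least
\[A_{Y,B+F}(u)+y(1-\deg F),\]
with equality for valuations invariant under scaling. So this pair is lc.

The construction of charts applies equally at the vertex. It gives an lc pair $(U,S)$, with $S$ and $K_U+S$ Cartier, and log forms of order $\varphi_l(u)+y\deg L_l$. Theorem~\ref{gkkp} at $E$ gives $\deg L_l\geq0$.

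By Abhyankar's lemma, the normalised pullback of $U$ to the blow-up of the vertex is toroidal over a generic point of the intersection of $E$ with the cone over $F$. Let $V$ be the normalisation of the component of $S$ through such a point, and let $S_V$ be the different. It is integral, hence reduced. Restrict the forms to $V$ by (O4). At a prime divisor of $V$ outside $S_V$, both $U$ and $S$ are smooth, so the restrictions are regular there. Along $S_V$ they have nonnegative order by (O4) and Theorem~\ref{gkkp}.

Now (1) follows from (O4). For (2), apply (O4) to the divisor over $V$ given by the toroidal point. The valuations $w_j$ have $y>0$, and their restrictions to $k(Y)$ are multiples of a component of $F$, where $A_{Y,B+F}$ and all $\varphi_l$ vanish.
\end{proof}

\subsection{Running the MMP}
\begin{lem}\label{game}
Consider a Fano model of dimension at most $n$ with $F=0$, which is lc for weights $c_l$ with $\sum c_l\deg L_l=1$. Let $N$ be as in Theorem~\ref{compl}.
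\begin{enumerate}
\item If $(Y,B)$ is $\delta$-lc, the denominators of the numbers $\deg L_l$ are bounded in terms of $n$ and $\delta$.
\item Let $P$ be a prime divisor over $Y$ with $A_{Y,B}(P)<1/N$, and put $a=(A_{Y,B}-\sum c_l\varphi_l)(P)$. Then there is a Fano model $(G,B_G,F)$ over an extension of $k$, with $\dim G\leq\dim Y$ and $f:=\deg F\in(0,1]$, such that
\[\sum c_l\varphi_l^G(u)\leq A_{G,B_G+F}(u)+a\,u(F),\qquad\sum c_l\deg L^G_l=1-f+af .\]
If $\deg L_l>0$ and $\varphi_l(P)=0$, then $\deg L_l^G>0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $m_P\leq1/\delta$. By Theorem~\ref{bab} there is a very ample divisor for which $-(K_Y+B)$ has bounded degree. Intersect $L_l$ and $K_Y+B$ with a general curve section.

(2) The divisor $P$ is an lc place of a complement $\Gamma\geq B$ given by Theorem~\ref{compl}. Let $Y_1\to Y$ be a $\bQ$-factorial model which contains $P$ and has no other exceptional divisor. It is of Fano type. Define $B_1,H_1,L_{l,1}$ as the strict transforms away from $P$, with coefficients $0$, $0$ and $-P(\fb_l)$ along $P$. Then
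\[K_{Y_1}+B_1+(1-a)P+\sum c_lL_{l,1}\]
is the pullback of $K_Y+B+\sum c_lL_l\sim_\bR0$.

Run a $(-P)$-MMP \cite{BCHM}. It ends with a Mori fibre space on which $P$ is relatively ample. Let $G$ be the geometric generic fibre, let $F$ be the restriction of $P$, and restrict the other divisors as well. They are all $\bQ$-linearly proportional on $G$.

The MMP is crepant for $(Y,\Gamma)$, for a klt Calabi--Yau pair $(Y,B')$ with $B'\geq B$, and for the displayed divisor. The first two facts show that $(G,B_G+F)$ is lc, that $(G,B_G)$ is klt, and that $-(K_G+B_G)\sim_\bQ\Gamma_G-B_G\geq F$. The third gives the two formulas. If $\varphi_l(P)=0$, then $L_{l,1}$ is the pullback of $L_l$. So it is big when $\deg L_l>0$, and then it has positive degree on $G$.
\end{proof}

\subsection{A bound for the index}
\begin{lem}\label{index}
Fix $d,q\in\bN$. Let $(Y,B)$ be a projective klt pair of dimension $d$, with $B=\sum(1-1/m_P)P$. Let $D$ be an ample $\bQ$-divisor whose coefficient at $P$ has denominator dividing $m_P$, with $-(K_Y+B)\sim_\bQ\rho D$. Suppose that the interval $[u(D),\,u(D)+qA_{Y,B}(u)]$ contains an integer for every integer-valued divisorial valuation $u$. Then $\rho$ is bounded in terms of $d$ and $q$.
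\end{lem}
\begin{proof}
Let $Z=\operatorname{Proj}R[x]$, where $R=\bigoplus_jH^0(Y,\lfloor jD\rfloor)s^j$ and $\deg x=1$, and let $Z_\infty=\{x=0\}$. For a valuation $\nu$ of $k(Y)(s)$ with restriction $u$ to $k(Y)$, put $y=\nu(s)-u(D)$ and $y^\pm=\max(\pm y,0)$. Then $\nu(Z_\infty)=y^-$.

Write $\Div\eta+B+\rho D=\Div g$ with $g\in k(Y)^*\otimes\bQ$, and consider the $\bQ$-form $\Omega=g^{-1}s^\rho\,\eta\wedge\dlog s$. We have $\nu(\Omega)\geq A_{Y,B}(u)+\rho y$, with equality for valuations invariant under scaling. Hence $\Div\Omega=-B_Z-(\rho+1)Z_\infty$. Here $B_Z$ has coefficient $1-m'_P/m_P\geq0$ along the cone over $P$, where $m'_P$ is the denominator of $D$ at $P$. So $(Z,B_Z)$ is klt and $-(K_Z+B_Z)$ is ample.

We may assume $m=\lfloor\rho\rfloor\geq1$. Let $\mu_m$ act on $Z\times\bA^1_z$ by scaling $s$ and $z$ by the same faithful character. The action is free in codimension one. The quotient maps to $\bA^1$ by $z^m$, and the fibre over $0$ has multiplicity $m$. By Theorem~\ref{mult} it suffices to show that vertical divisors over the quotient pair have log discrepancy at least $\delta=1/(q+1)$. This is clear away from $0$.

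Extend the valuation of a divisor over $0$ to a valuation $\nu$ of $k(Y)(s,z)$. Then $u$ is integer-valued, $\nu(s/z)\in\bZ$ and $\nu(z)\geq1/m$. The log discrepancy is at least
\[A_{Y,B}(u)+\rho y^++y^-+\nu(z).\]
Suppose this is less than $\delta$. Choose $e\in[0,qA_{Y,B}(u)]$ with $u(D)+e\in\bZ$. Then $y\equiv\nu(z)+e\pmod\bZ$, and $1/m\leq\nu(z)+e<q\delta<1$. If $y\geq0$, then $\rho y\geq1$. If $y<0$, then $y^->1-q\delta=\delta$. Both are impossible.
\end{proof}

\section{A gap theorem and log canonical models}
\subsection{The gap theorem}
\begin{thm}\label{gap}
Fix $n$ and a DCC set $I$. There is $\ep>0$ with the following property. Let $\Phi$ be a weighted system with weights in $I$ on an lc pair $(X,S)$ of dimension at most $n$ over $k$. If $(1-\ep)\Phi$ is lc, then $\Phi$ is lc.
\end{thm}

By \eqref{absorb}, the theorem has the following variant when $X$ is klt, $S$ is principal and $t(\Phi)$ is fixed:
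\begin{equation}\label{gapS}
(1-\ep)\Phi(w)\leq A_{X,S}(w)+\ep\,w(S)\ \text{ for all }w\quad\Longrightarrow\quad\Phi\leq A_{X,S}.
\end{equation}
We prove the theorem by induction on $n$, together with the next lemma.

\begin{lem}\label{globalgap}
Assume Theorem~\ref{gap} in dimension $d$, and fix a DCC set $I$. There is $b_0>0$ with the following property. Consider a Fano model of dimension at most $d$ with $0<f=\deg F\leq1$. Suppose that it is lc for weights $c_l\in I$ of total differential weight at most $1$. Then $b=\sum c_l\deg L_l-(1-f)$ does not lie in $(0,b_0)$.
\end{lem}
\begin{proof}
Suppose $b>0$, and let $\ep$ be given by Theorem~\ref{gap}. By Lemma~\ref{adj}(2) the system on $V$ is not lc for the weights $c_l$. So it is not lc for the weights $(1-\ep)c_l$ either. By Lemma~\ref{adj}(1), $(1-\ep)\sum c_l\deg L_l>1-f$.

Choose $q$, depending only on $d$ and $I$, such that $c'_l=\lfloor qc_l\rfloor/q\geq(1-\ep)c_l$. Put $D=q(K_Y+B+F+\sum c'_lL_l)$. Since $\deg L_l\geq0$, we have $0<\deg D\leq qb$. The function $\beta=A_{Y,B+F}-\sum c'_l\varphi_l$ satisfies $0\leq\beta\leq A_{Y,B}$. By (O3), for integer-valued $u$,
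\[u(D)+q\beta(u)=q\,u(\eta)-\sum qc'_l\,u(\fb_l)\in\bZ .\]
So Lemma~\ref{index} bounds $\deg D$, and hence $b$, away from zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
There is nothing to prove for $n=0$. Suppose that there is a sequence of counterexamples with $\ep\to0$. We omit the index.

The number of differential sets is bounded. After passing to a subsequence, it is constant and the weights of these sets are nondecreasing. Replacing these weights by their limits multiplies $\Phi$ by at most $1+o(1)$, so we may assume that $t(\Phi)$ is constant. Pass to a dlt modification and a local index one cover of $S$, and use \eqref{absorb}. After enlarging $I$ by finitely many numbers, we may assume that $X$ is klt and $S=0$.

Put $1-\lambda=\inf A_X/\Phi$, so that $\lambda>0$ and $\lambda\to0$. Apply Corollary~\ref{kollar} to $(1-\lambda)\Phi$ and $\Phi$. If $X$ becomes a curve, then $1/(1-\lambda)=\sum c_lE(\fa_l)$ lies in a fixed DCC set. This happens only finitely often. So Lemma~\ref{tofano} gives a Fano model $Y$ of dimension less than $n$. It is lc for the weights $(1-\lambda)c_l$, and $\sum c_l\deg L_l=1/(1-\lambda)$.

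By Lemma~\ref{game}(1) and the DCC again, for each $\delta>0$ only finitely many of the pairs $(Y,B)$ are $\delta$-lc. So there are divisors $P$ with $A_{Y,B}(P)\to0$. By induction, applied on charts, the model is eventually lc for the weights $c_l$. Hence
\[a=\Big(A_{Y,B}-(1-\lambda)\sum c_l\varphi_l\Big)(P)\geq\lambda A_{Y,B}(P)>0,\]
and $a\to0$.

Apply Lemma~\ref{game}(2) with the weights $(1-\lambda)c_l$. By \eqref{gapS} in dimension $n-1$, the model $G$ is eventually lc for the weights $c_l$. But
\[\sum c_l\deg L_l^G-(1-f)=\frac{\lambda(1-f)+af}{1-\lambda}\]
is positive and tends to $0$. This contradicts Lemma~\ref{globalgap}.
\end{proof}

\subsection{Log canonical models}
Let $\fa_l$ be finite sets of rational forms on a complex variety $X$, with weights $c_l$ of total differential weight $t\leq1$. Take a resolution $W\to X$ and an snc divisor $D$ which contains the exceptional divisors. Choose them so that, outside $D$, no $\fa_l$ has a divisorial pole or a common divisorial zero.

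Let $Y\to W$ be projective and birational, with $Y$ $\bQ$-factorial and klt. Let $E_Y$ be the reduced sum of the strict transform of $D$ and the exceptional divisors, and put
\[\Phi^Y(w)=\sum_lc_l\Big(w(\fa_l)-\sum_{P\subset E_Y}P(\fa_l)\,w(P)\Big).\]

\begin{thm}\label{models}
There is such a $Y$ with $\Phi^Y\leq A_{Y,E_Y}$.
\end{thm}
\begin{proof}
Fix $\theta\in(0,1)$. For $\tau\in[0,\theta]$ put
\[\alpha^Y_\tau(w)=A_Y(w)-\theta\,w(E_Y)-\tau\Phi^Y(w).\]
As in \eqref{absorb}, on local index one covers $A_Y-\alpha_\tau^Y$ is a weighted system. Its weights are $\tau c_l$ and $\theta-\tau t$, and its differential weight is $\tau t<1$. Let $\Sigma$ be the set of $\tau$ such that $\alpha_\tau^Y\geq0$ for some $Y$. Then $0\in\Sigma$, and $\Sigma$ contains its supremum $\tau$ by Theorem~\ref{gap}. We claim that $\tau=\theta$. Granting this, choose $\theta$ close to $1$ and apply Theorem~\ref{gap} to $w(E_Y)+\Phi^Y(w)$ to finish the proof.

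Suppose that $\tau<\theta$ and $\alpha=\alpha^Y_\tau\geq0$. Call a prime divisor with $\alpha=0$ a \emph{place}. Places are exceptional over $Y$, since $\theta<1$ and $\tau t<1$. By \eqref{tensorial}, both $\alpha$ and $\alpha'=\alpha-(1-\tau t)A_Y$ are tensorial on the members of a finite affine cover of $Y$.

The centres of places have only finitely many maximal elements $Z_1,\dots,Z_p$. Indeed, given infinitely many, Theorem~\ref{exact} would give a place whose centre contains infinitely many of them.

Let $E$ be a place with centre $Z_1$, and let $\fq_m$ be its valuation ideals. On a member of the cover which meets $Z_1$, let $w_m$ compute $\lct(\fq_m)$ as in Proposition~\ref{approx}. Then $\limsup\alpha'(w_m)\leq\alpha'(E)$. Since $\alpha(w_m)\geq0=\alpha(E)$, this gives $\liminf A_Y(w_m)\geq A_Y(E)$. Thus $m\lct(\fq_m)\to A_Y(E)$, and $E$ has log discrepancy less than $1$ for some klt pair on $Y$.

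By \cite[Corollary 1.4.3]{BCHM} there is a $\bQ$-factorial klt model $Y'\to Y$ which extracts only $E$. As $Y$ is $\bQ$-factorial, $-E$ is ample over $Y$, so $E$ is the preimage of $Z_1$. Moreover
\[\alpha^{Y'}_\tau(w)=\alpha^Y_\tau(w)+(1-\theta)\,w(E).\]
Hence $\alpha_\tau^{Y'}\geq0$, and its places are the old places whose centre is not in $Z_1$.

After $p$ such steps there are no places. Then $\inf\alpha/A_Y>0$ by Theorem~\ref{exact}. Also $\Phi^Y\leq CA_Y$ for some $C$, since locally each form can be wedged with regular forms to a nonzero top form. So $\tau$ can be increased, a contradiction.
\end{proof}

\begin{cor}\label{attained}
Let $\Phi$ be an lc weighted system on a localisation $U$ of a klt variety $X$. Let $\Psi\neq0$ be a weighted system with no differential sets. Then $s_0=\inf(A_X-\Phi)/\Psi$ is attained by a divisor over $U$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{models} to $\Phi+(s_0+1)\Psi$. Since $\Psi^Y\geq0$, for $s\leq s_0+1$ we have
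\[(A_X-\Phi-s\Psi)(w)\geq\sum_{P\subset E_Y}(A_X-\Phi-s\Psi)(P)\,w(P).\]
If $w$ is centred on $U$, only divisors $P$ over $U$ contribute. So one of them attains the infimum.
\end{proof}

\section{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{main}]
(1) For $\cT_n$, apply Theorem~\ref{exact} to $\alpha=A_X-s\,w(\fa)$ and $\alpha'=A_X-w(\fa)$, where $s<1$ is the infimum. For $\cL_n(I)$, use Corollary~\ref{attained}. The same arguments apply to the infimum over a whole klt variety of dimension at most $n$ over $k$. So such thresholds also lie in $\cT_n$ or $\cL_n(I)$.

(2) Suppose that thresholds $s_i$ strictly increase. Put $s'_i=\lim s_i$ if the limit is finite, and $s'_i=s_i+1$ otherwise. The $s_i'$ form a DCC set and $s_i/s'_i\to1$. By Theorem~\ref{gap} the $i$-th system is lc with the weight $s'_i>s_i$ for large $i$. This is a contradiction.

(3) Write $\cS_n$ for $\cT_n$ or $\cL_n(I)$. We give the index $0$ to the set $\fa_0$ whose weight $s$ varies.

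We first show that every $s\in\cS_{n-1}$ is an accumulation point of $\cS_n$. For $s=0$, use the functions $z^m$ on $\bA^1$. Otherwise pull the data back to $X\times\bA^1_z$ and replace $\fa_0$ by $\fa_0\cup\{z^m\}$. A valuation $\nu$ which restricts to $w$ has log discrepancy at least $A_X(w)+\nu(z)$, with equality for the monomial extensions of $w$. By (O2) the new threshold at $(x,0)$ is $s+1/m$. It lies in $\cS_n$ for large $m$.

For the converse we use induction on $n$. The members of $\cS_1$ have the form $(1-\sum m_lc_l)/m$ with $c_l\in I$ and nonnegative integers $m_l$, $m$. These accumulate only at $0$. Let $n\geq2$. By induction $\cS_{n-1}$ is closed.

We note that $\cS_{n-1}$ also contains the corresponding thresholds on lc pairs $(X,S)$ of dimension less than $n$. Indeed, after a dlt modification and local covers, $X$ is klt and $S=\Div g$. Adjoin $z=g^{1/m}$ and multiply the differential sets by $z$. This gives a system on a klt variety, for which $A-\Phi$ has increased by $(1-t(\Phi))w(S)/m$. The new thresholds converge to the old one as $m\to\infty$.

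Now let $s_i\in\cS_n$ be distinct and converge to $s>0$. By (2) we may assume that they strictly decrease. It suffices to show that $\cS_{n-1}$ meets $[s,s_i]$ for infinitely many $i$. So we may assume $s_i\notin\cS_{n-1}$. By (1), Corollary~\ref{kollar} and Lemma~\ref{tofano}, there is a Fano model $Y$ of dimension $n-1$ which is lc for the weight $s_i$, with
\[\deg L_0>0,\qquad s_i\deg L_0+\sum_{l\neq0}c_l\deg L_l=1 .\]
If the denominators of the degrees are bounded, this equation has only finitely many solutions $s_i>s$. So by Lemma~\ref{game}(1) there are divisors $P$ with $A_{Y,B}(P)\to0$. Let $a$, $f$ and $G$ be given by Lemma~\ref{game}(2) for the weight $s_i$. Then $a\to0$.

By \eqref{gapS}, the model $G$ is lc for the weight $s$ when $i$ is large. For this weight, the number $b$ of Lemma~\ref{globalgap} is
\[b=af-(s_i-s)\deg L_0^G\leq a .\]
Hence $b\leq0$ for large $i$.

We claim that $\deg L_0^G>0$. If $a>0$, this follows from $b\leq0$. If $a=0$, then $\varphi_0(P)=0$, since otherwise $s_i$ would be the threshold on a chart of $Y$ and would lie in $\cS_{n-1}$. In this case the last statement of Lemma~\ref{game} applies.

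So there is a unique $s'$ with $s'\deg L^G_0+\sum_{l\neq0}c_l\deg L_l^G=1-f$, and $s\leq s'\leq s_i$. If $G$ is lc for the weight $s'$, then $s'$ is the threshold on the pair $(V,S_V)$ of Lemma~\ref{adj}. Otherwise some chart of $G$ has its threshold in $[s,s')$. In both cases $\cS_{n-1}$ meets $[s,s_i]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_fol}]
We may assume that $X$ is affine. Let $(X',S)$ be given by Proposition~\ref{dlt}.

Consider the threshold of $M$ with respect to $(\sF,\Delta)$. Every component of $S$ has log discrepancy $0$ for $(\sF,\Delta)$. If $M$ has positive order along one of them, this component computes the threshold, which is $0$. Otherwise $X'\to X$ is crepant for every $s$, with boundary $\Delta'+sM'+S^{\mathrm{ninv}}$, where the primes denote strict transforms. Pass to local index one covers on which all these divisors and their components are principal. By \eqref{formdisc}, the log discrepancy is
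\[A_{X',S}(w)-w(\omega_\sF)-w(\Delta'+sM').\]
By \eqref{absorb} we may drop $S$ without introducing a new weight. So the threshold is attained, by Corollary~\ref{attained}.

Suppose that such thresholds $s_i$ strictly increase, and choose $s'_i$ as in the proof of Theorem~\ref{main}(2). The coefficients of the divisors $\Delta_i+s'_iM_i$ lie in a DCC set, and Theorem~\ref{gap} gives a contradiction. This proves (1).

The same formula shows that $\LCT_{n,r}(I,\bN)\subset\cL_n(I\cup\{1\})$. Hence (2) follows from Theorem~\ref{main}(3) and (1).

Now consider an interpolated threshold in $(0,1)$. At a component of $S$, the log discrepancies of $K_X$ and of $K_\sF$ are nonpositive, while a strict convex combination of them is nonnegative. So both vanish. By \eqref{formdisc}, the threshold is that of $\omega_\sF$ on an lc pair of dimension $n$. As shown in the previous proof, it lies in the closed set $\cT_n$. Therefore the closure of $\ILCT_n$ lies in $\cT_n\cup\{1\}$. This set is rational, it satisfies the ACC, and its $n$-th derived set is $\{0\}$.

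Finally let $n\geq2$, and let $\sF$ be the foliation on $\bA^n$ given by $g=\sum x_i^{a_i}$ with $a_i\geq2$. Then $\omega_\sF=dg$. If $w(g)>0$, then $w(dg)=w(g)$ by (O1). Otherwise $dg$ is part of a frame at the centre of $w$, so $w(dg)\leq A_{\bA^n}(w)$. The interpolated threshold is therefore $\lct(g)=\min\{1,\sum1/a_i\}$. The $n$-th derived set of these numbers contains $0$. Hence the closure of $\ILCT_n$ is compact, it is well ordered by $\geq$, and its $n$-th derived set consists of its last element. So its order type is $\omega^n+1$. The examples are foliations, so the same holds when only foliations are allowed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_model}]
Apply Theorem~\ref{models} to the single rational form $\iota_\xi\eta$ with weight $1$. By \eqref{formdisc}, $A_{Y,E_Y}-\Phi^Y$ is the log discrepancy of $(\sF_Y,E_Y^{\mathrm{ninv}})$, so this pair is lc. It remains lc when the non-exceptional components are removed from the boundary.
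\end{proof}

\end{document}
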